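# The one percent property for linear groups and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a probability measure on a discrete group, and let $\delta$ be the supremum of its masses on cosets of amenable subgroups. For $\mathrm{GL}_d(K)$, with $K$ any field, we prove that convolution by $\mu$ on $\ell^2$ has norm at most $C_d\delta^{c_d}$. This solves the one percent problem of Becker and Breuillard, with a polynomial bound independent of the field. For hyperbolic groups we prove the bound $C\sqrt\delta\log(e/\delta)$. It is optimal for every non-elementary hyperbolic group, and in particular for nonabelian free groups.

## 1. Introduction

Let $\Gamma$ be a discrete group and $\lambda$ its left regular representation on the real Hilbert space $\ell^2\Gamma$. A measure on $\Gamma$ is a nonnegative summable function. Put
$$\lambda(\mu)=\sum_g\mu(g)\lambda(g),\qquad \rho(\mu)=\|\lambda(\mu)\|,\qquad \delta(\mu)=\sup\{\mu(gA): g\in\Gamma,\ A\le\Gamma\text{ amenable}\}.$$
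We call the sets $gA$ *amenable cosets*. One always has $\delta(\mu)\le\rho(\mu)$. The group has the *one percent property*, with modulus $f>0$, if every probability measure with $\rho(\mu)>\varepsilon$ gives mass at least $f(\varepsilon)$ to some amenable coset.

### Previous results

The question for free groups goes back to Sert's thesis (see [BJ]). Becker and Breuillard [BB] proved a "ninety-nine percent" theorem for linear groups, which concerns $\rho(\mu)$ close to $1$. They asked whether $\mathrm{GL}_d(K)$ has the one percent property with a modulus depending only on $d$ [BB, §1.5.9].

Breuillard and Jacobé de Naurois [BJ] proved the one percent property for free groups and fully residually free groups, with modulus $\exp(-8^{21}\varepsilon^{-14})$. Their proof uses Ozawa's uniform exactness of free groups [Oz]. They conjectured the property for hyperbolic groups, for finitely generated linear groups and for $\mathrm{GL}_d(\mathbb C)$. They also suggested that free groups might have a polynomial modulus. To my knowledge, these are the best previous results.

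### New results

We prove all of these conjectures and determine the optimal order of the modulus for free and hyperbolic groups.

**Theorem A.** *For every $d$ there are $C_d,c_d>0$ such that, for every field $K$ and every probability measure $\mu$ on the discrete group $\mathrm{GL}_d(K)$,*
$$\rho(\mu)\le C_d\,\delta(\mu)^{c_d}.$$

**Theorem B.** *For every hyperbolic group $\Gamma$ there is $C$ such that every probability measure $\mu$ on $\Gamma$ satisfies*
$$\rho(\mu)\le C\sqrt{\delta(\mu)}\,\log\frac{e}{\delta(\mu)}.$$
*If $\Gamma$ is non-elementary, its best possible modulus has order $\varepsilon^2/\log^2(1/\varepsilon)$ as $\varepsilon\to0$.*

Both inequalities pass to subgroups. In particular, a single constant in Theorem B works for all free groups. We make no attempt to optimize $c_d$. Theorem B follows from an incidence estimate that has no logarithmic loss.

**Theorem C.** *For every hyperbolic group $\Gamma$ there is $C$ such that, for all probability measures $\mu$, finite sets $X,Y\subset\Gamma$ and integers $m\ge1$,*
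$$\mu\{g:|gX\cap Y|\ge m\}\le C\,\delta(\mu)\,\frac{|X||Y|}{m^2}.$$

### Methods

Neither proof uses uniform exactness.

For Theorem A we choose a set $B$ of non-negligible mass whose arithmetic height, measured from the best base points, is minimal. A martingale inequality shows that a random product $g$ of bounded length has much larger height than $B$, except with polynomially small probability. The product formula then shows that $\lambda(g)$ has small norm once it is averaged over $B$ on both sides. An extremal argument converts this into a bound for $\rho(\mu)$.

The use of specialization, heights and ping-pong with overlapping sets is inspired by [Br, BB]. The one deep input is Breuillard's height gap theorem [Br]. Section 4 uses a linear form of escape from subvarieties [EMO].

Theorem C combines random tree approximation, in the spirit of [Ba], with random sampling as in [CS]. It also uses a periodicity argument of the kind found in work on product sets [Ra, DS]. The passage to Theorem B is a dyadic decomposition as in [BL].

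### Conventions

We write $\mu|_S$ for the restriction of $\mu$ to $S$, and put $\mu_S=\mu|_S/\mu(S)$ and $\check\mu(g)=\mu(g^{-1})$. Both $\rho$ and $\delta$ are unchanged by translating the measure or enlarging the ambient group. Kesten's formula $\rho(\mu)=\lim_n(\check\mu*\mu)^{*n}(1)^{1/2n}$ gives
$$\rho(\mu)\le\rho(\phi_*\mu)\quad\text{for every homomorphism }\phi.\tag{1}$$

In Sections 2–4, implied constants in $\ll$, $\gg$ and $O(\cdot)$ depend only on $d$. The same holds for the exponent $c>0$, which may change from line to line. In Sections 5–6, implied constants depend only on $\Gamma$.

## 2. Heights on $\mathrm{SL}_d$

Fix $d\ge2$ and put $D=d^2$. Let $k$ be a global field, with absolute values $|\cdot|_v$ and weights $n_v>0$ satisfying the product formula $\sum_v n_v\log|x|_v=0$ for $x\in k^\times$. For a number field we use the normalization of the absolute Weil height, with the usual absolute value at archimedean places.

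Put $\kappa_v=1$ if $v$ is archimedean and $\kappa_v=0$ otherwise. Then $\kappa=\sum_v n_v\kappa_v$ equals $1$ for number fields and $0$ for function fields.

### Spaces of norms

Let $\mathcal X_v$ be the set of norms on $k_v^d$ of the form
$$p\Big(\sum_i x_ie_i\Big)=\big\|(\exp(t_i)|x_i|_v)_i\big\|,\qquad \det(e_1,\dots,e_d)=1,\quad \sum_i t_i=0.$$
The norm on the right is $\ell^2$ if $v$ is archimedean and $\ell^\infty$ otherwise. The group $\mathrm{SL}_d(k_v)$ acts by $(gp)(\xi)=p(g^{-1}\xi)$.

This is the standard model of the symmetric space or Bruhat–Tits building [GI, Pa]. Any two norms $p,q\in\mathcal X_v$ have the above form in a common basis, with parameters $t_i$ and $t_i'$. The invariant metric $\partial_v(p,q)=(\sum_i(t_i-t_i')^2)^{1/2}$ makes $\mathcal X_v$ a complete CAT(0) space. We mostly use
$$\operatorname{dist}_v(p,q)=\sup_{\xi\ne0}\Big|\log\frac{q(\xi)}{p(\xi)}\Big|=\max_i|t_i-t_i'|,$$
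which satisfies $\operatorname{dist}_v\le\partial_v\le\sqrt d\operatorname{dist}_v$. Since $\sum_i(t_i-t'_i)=0$,
$$\max_{\xi\ne0}\log\frac{q(\xi)}{p(\xi)}\ge\frac1d\operatorname{dist}_v(p,q).\tag{2}$$

Let $\mathcal X$ be the set of families $p=(p_v)$ such that $p_v$ is the standard norm for all but finitely many $v$. The group $\mathrm{SL}_d(k)$ acts on $\mathcal X$. For $p,q\in\mathcal X$ and $\xi\in k^d\setminus\{0\}$, put
$$\operatorname{dist}(p,q)=\sum_vn_v\operatorname{dist}_v(p_v,q_v),\qquad h_p(\xi)=\sum_vn_v\log p_v(\xi).$$
The *radius* of a nonempty finite set or tuple $A$ in $\mathrm{SL}_d(k)$ is
$$\operatorname{rad}(A)=\inf_{p,q\in\mathcal X}\ \max_{a\in A}\operatorname{dist}(ap,q).$$
It is invariant under left and right translation of $A$.

A tuple is in *general position* if any $D$ of its terms form a basis of the matrix space $M_d(k)$. Throughout Sections 2 and 3 we fix an integer
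$$m=m(d)\ge D+d(D+1)$$
that is also large enough for Lemma 2.4.

### Consequences of the product formula

**Lemma 2.1.** *Let $a_1,\dots,a_D\in\mathrm{SL}_d(k)$ be a basis of $M_d(k)$, and suppose $\operatorname{dist}(a_ip,q)\le r$ for all $i$. There are numbers $E_v\ge0$ with $\sum_v n_vE_v\ll r+\kappa$ such that, for all $v$, all $q'_v\in\mathcal X_v$ and all $\xi\in k_v^d\setminus\{0\}$,*
$$\max_i\log\frac{q'_v(a_i\xi)}{q_v(a_i\xi)}\ge\frac1d\operatorname{dist}_v(q_v,q'_v)-E_v.$$

*Proof.* Let $\|T\|_v$ be the operator norm of a matrix $T$ from $p_v$ to $q_v$. Let $\operatorname{Det}$ denote the determinant of $D$ vectors in $M_d$. Then
$$|\operatorname{Det}(T_1,\dots,T_D)|_v\le(D!)^{\kappa_v}\prod_i\|T_i\|_v.\tag{3}$$
To see this, use bases $(e_j)$ and $(f_i)$ of determinant $1$ adapted to $p_v$ and $q_v$. In these bases the entries of a matrix satisfy $|T_{ij}|_v\le\|T\|_v\,p_v(e_j)/q_v(f_i)$. Since $\prod_{i,j}p_v(e_j)/q_v(f_i)=1$, expanding the determinant gives (3).

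Define
$$E_v=\kappa_v\log(D\cdot D!)+\sum_i\log\|a_i\|_v-\log|\operatorname{Det}(a_1,\dots,a_D)|_v.$$
By (3), $E_v\ge0$. Since $\log\|a_i\|_v\le\operatorname{dist}_v(a_ip_v,q_v)$, the product formula gives $\sum_v n_vE_v\ll r+\kappa$.

By (2), choose $\zeta$ with $\log(q'_v(\zeta)/q_v(\zeta))\ge\operatorname{dist}_v(q_v,q'_v)/d$. There is a linear form $\varphi$ with $\varphi(\xi)=1$ and $|\varphi(x)|_v\le p_v(x)/p_v(\xi)$ for all $x$. At an archimedean place, use orthogonal projection. At the other places, use a coordinate at which the maximum defining $p_v(\xi)$ is attained.

The matrix $T:x\mapsto\varphi(x)\zeta$ satisfies $T\xi=\zeta$ and $\|T\|_v\,p_v(\xi)\le q_v(\zeta)$. Write $T=\sum_i c_ia_i$. Cramer's rule and (3) give $|c_i|_v\|a_i\|_v\le D^{-\kappa_v}e^{E_v}\|T\|_v$. Hence
$$|c_i|_v\,q_v(a_i\xi)\le D^{-\kappa_v}e^{E_v}q_v(\zeta).$$
As $\zeta=\sum_i c_ia_i\xi$, we obtain
$$q'_v(\zeta)\le D^{\kappa_v}\max_i|c_i|_v\,q'_v(a_i\xi)\le e^{E_v}q_v(\zeta)\max_i\frac{q'_v(a_i\xi)}{q_v(a_i\xi)}.\qquad\square$$

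**Lemma 2.2.** *There is $C_1=C_1(d)$ with the following properties.*

*(a) Let $a_1,\dots,a_D\in\mathrm{SL}_d(k)$ be a basis of $M_d(k)$. If $\operatorname{dist}(a_ip,q)\le r$ and $\operatorname{dist}(a_ip',q')\le r$ for all $i$, then $\operatorname{dist}(p,p')$ and $\operatorname{dist}(q,q')$ are at most $C_1(r+\kappa)$.*

*(b) Let $a_1,\dots,a_m\in\mathrm{SL}_d(k)$ be in general position, with $\operatorname{dist}(a_ip,q)\le r$ for all $i$. If $\operatorname{dist}(q,q')>C_1(r+\kappa)$, then for every $\xi\in k^d\setminus\{0\}$ there is $i$ with $h_{q'}(a_i\xi)>h_q(a_i\xi)$.*

*Proof.* (a) At each place, use (2) to choose $\xi\neq0$ with $p'_v(\xi)\le p_v(\xi)$. Then
$$\log\frac{q'_v(a_i\xi)}{q_v(a_i\xi)}\le\operatorname{dist}_v(a_ip'_v,q'_v)+\operatorname{dist}_v(a_ip_v,q_v).$$
Apply Lemma 2.1, bound the maximum of the right-hand sides by their sum, and sum over $v$ with weights $n_v$. This gives $\operatorname{dist}(q,q')\ll r+\kappa$. Finally, $\operatorname{dist}(p,p')\le\operatorname{dist}(q,q')+2r$.

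(b) Let $E'_v$ be the sum of the numbers $E_v$ over all $D$-element subtuples. Put $u_{i,v}=\log(q'_v(a_i\xi)/q_v(a_i\xi))$ and $t_v=\operatorname{dist}_v(q_v,q'_v)$. By Lemma 2.1, $u_{i,v}\ge t_v/d-E'_v$ for all but at most $D-1$ indices $i$. For every $i$ we have $u_{i,v}\ge-t_v$. Therefore
$$\sum_iu_{i,v}\ge\Big(\frac{m-D}d-D\Big)t_v-mE'_v\ge t_v-mE'_v.$$
Summing over $v$ gives
$$\sum_i\big(h_{q'}(a_i\xi)-h_q(a_i\xi)\big)\ge\operatorname{dist}(q,q')-O(r+\kappa).$$
This is positive if $C_1$ is large enough. $\square$

### Growth of products

**Lemma 2.3.** *Let $A_1,\dots,A_n$ be $m$-tuples in $\mathrm{SL}_d(k)$, and let $q\in\mathcal X$. There are $a_i\in A_i$ such that*
$$\operatorname{dist}(q,a_1\cdots a_nq)\gg n^{-1/2}\sum_{i=1}^n\operatorname{rad}(A_i).$$
*The implied constant is independent of $n$.*

*Proof.* Points $x_1,\dots,x_m$ of a complete CAT(0) space have a barycentre $b$, the unique minimizer of $\sum_j\partial(\cdot,x_j)^2$. For every point $z$, Jensen's inequality and the variance inequality [St, §§4, 6] give
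$$\frac1m\sum_j\partial(z,x_j)\ge\partial(z,b),\qquad \frac1m\sum_j\partial(z,x_j)^2\ge\partial(z,b)^2+\frac1m\sum_j\partial(b,x_j)^2.\tag{4}$$

Put $p_n=q$. Recursively, let $p_{i-1}\in\mathcal X$ be the place-by-place barycentre of $(ap_i)_{a\in A_i}$. Put $s_{i,v}=\max_{a\in A_i}\partial_v(ap_{i,v},p_{i-1,v})$. Then $\operatorname{rad}(A_i)\le\sum_vn_vs_{i,v}$.

Choose the terms $a_i\in A_i$ independently and uniformly. Fix $v$, and put
$$Z_i=\partial_v(q_v,a_1\cdots a_i\,p_{i,v}),\qquad S=\Big(\sum_is_{i,v}^2\Big)^{1/2}.$$
Apply (4) with $z=(a_1\cdots a_{i-1})^{-1}q_v$. It shows that both $Z_i$ and $Z_i^2-\frac1m\sum_{j\le i}s_{j,v}^2$ are submartingales. Also $|Z_i-Z_{i-1}|\le s_{i,v}\le S$.

We claim that $\mathbb EZ_n\ge S/(2m+1)$. This is clear if $Z_0\ge S$, so assume $Z_0<S$. Let $G$ be the event that $Z_i<S$ for all $i\le n$. Put $\tau=n$ on $G$, and otherwise let $\tau$ be the first $i$ with $Z_i\ge S$. Then $0\le Z_\tau\le2S$. Optional stopping gives
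$$2S\,\mathbb EZ_\tau\ge\mathbb EZ_\tau^2\ge\mathbb P(G)S^2/m.$$
We also have $\mathbb EZ_\tau\ge(1-\mathbb P(G))S$. Together these give $(2m+1)\mathbb EZ_\tau\ge S$. Since $\mathbb EZ_n\ge\mathbb EZ_\tau$, the claim follows.

By Cauchy–Schwarz, $S\ge n^{-1/2}\sum_is_{i,v}$. Summing the claim over $v$ gives the required lower bound for $\mathbb E\operatorname{dist}(q,a_1\cdots a_nq)$. $\square$

### The height gap

Write $h(\theta)$ for the Weil height of $\theta\in\bar k$. At each place the spectral radius of a matrix is at most its operator norm. So every eigenvalue $\theta$ of $g\in\mathrm{SL}_d(k)$ satisfies $h(\theta)\le\operatorname{dist}(gp,p)$ for all $p\in\mathcal X$. By the triangle inequality,
$$h(\theta)\le2N\operatorname{rad}(A)\quad\text{for every eigenvalue $\theta$ of an element of }(A^{-1}A)^N.\tag{5}$$

We use the following form of Breuillard's theorem.

**Height gap theorem** ([Br], Corollary 1.7 of the arXiv version). *There are $N(d)$ and $\varepsilon(d)>0$ with the following property. If a finite set $F\subset\mathrm{GL}_d(\overline{\mathbb Q})$ contains $1$ and generates a group that is not virtually solvable, then some element of $F^{N(d)}$ has an eigenvalue of height greater than $\varepsilon(d)$.*

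**Lemma 2.4.** *If $m$ is large enough in terms of $d$ and $k$ is a number field, then every $m$-tuple $A$ in general position has $\operatorname{rad}(A)\gg1$.*

*Proof.* A virtually solvable group $H\le\mathrm{SL}_d(\overline{\mathbb Q})$ has a reducible subgroup of index at most some $J=J(d)$. For finite $H$ this follows from Jordan's theorem. For infinite $H$, the identity component of its Zariski closure is solvable and not scalar. By the Lie–Kolchin theorem, this component has between $1$ and $d$ nonzero weight spaces. They are proper subspaces permuted by $H$, so the stabilizer of one of them has index at most $d$.

A coset of a reducible group spans a proper subspace of $M_d$, so it contains fewer than $D$ terms of $A$. The tuple $A$ lies in a single coset of $\langle A^{-1}A\rangle$. If $m>DJ$, this group is therefore not virtually solvable. Apply the height gap theorem to $A^{-1}A$ and use (5). $\square$

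## 3. Spread measures over global fields

Call a finitely supported probability measure $\mu$ on $\mathrm{SL}_d(k)$ *$\eta$-spread* if every $B\subset\operatorname{supp}\mu$ with $\mu(B)>\eta$ spans $M_d(k)$ and satisfies $\operatorname{rad}(B)+\kappa>0$.

**Proposition 3.1.** *There is an even integer $n=n(d)$ such that, for every $\eta$-spread measure $\mu$, some nonempty $B\subset\operatorname{supp}\mu$ satisfies*
$$\big\|\lambda(\mu_B)^*\,\big(\lambda(\mu)\lambda(\mu)^*\big)^n\,\lambda(\mu_B)\big\|\ll\eta^c.$$

*Proof.* We may assume $\eta<1$. Among the subsets of the support of mass at least $\sqrt\eta$, choose $B$ of minimal radius $r$. Put $R=r+\kappa>0$, and choose $p,q$ with $\operatorname{dist}(ap,q)\le2R$ for all $a\in B$. The measure $\nu=\mu_B$ gives mass at most $\sqrt\eta$ to every proper subspace of $M_d(k)$.

Call $g\in\mathrm{SL}_d(k)$ *long* if $\operatorname{dist}(q,gq)>3C_1R$. The inverse of a long element is long.

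**Step 1. If $g$ is long, then $\|\lambda(\nu)^*\lambda(g)\lambda(\nu)\|\ll\eta^{1/4}$.**

Fix $\xi_0\in k^d\setminus\{0\}$ and put
$$U_g=\{x\in\mathrm{SL}_d(k):h_q(gx\xi_0)\le h_q(x\xi_0)\}.$$
For any $x$, consider $V=\{a\in B:ax\in U_g\}$. Lemma 2.2(b), with $q'=g^{-1}q$ and $\xi=x\xi_0$, shows that $V$ contains no $m$-tuple in general position.

Choose a maximal subset $V_0\subset V$ all of whose subsets of size at most $D$ are linearly independent. Then $|V_0|<m$, and every element of $V$ lies in the span of at most $D-1$ elements of $V_0$. Thus $V$ is covered by $2^m$ proper subspaces, and $\nu(V)\le2^m\sqrt\eta$.

Let $\Pi_g$ be the orthogonal projection onto $\ell^2(U_g)$. By convexity,
$$\|\Pi_g\lambda(\nu)f\|^2\le\sum_a\nu(a)\|\Pi_g\lambda(a)f\|^2=\sum_xf(x)^2\,\nu\{a:ax\in U_g\}\le2^m\sqrt\eta\,\|f\|^2.$$
The same bound holds for $\Pi_{g^{-1}}$. If $x\notin U_g$, then $gx\in U_{g^{-1}}$. Hence
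$$\lambda(g)=\lambda(g)\Pi_g+\Pi_{g^{-1}}\lambda(g)(1-\Pi_g).$$
The norm in question is therefore at most $\|\Pi_g\lambda(\nu)\|+\|\Pi_{g^{-1}}\lambda(\nu)\|\ll\eta^{1/4}$.

**Step 2. There is $c_0=c_0(d)>0$ such that a tuple $A=(a_1,\dots,a_m)$ of independent samples from $\mu$ satisfies**
$$\mathbb P(\operatorname{rad}(A)<c_0R)\ll\sqrt\eta.\tag{6}$$

Proper subspaces have $\mu$-mass at most $\eta$, so $A$ is in general position with probability $1-O(\eta)$. Put $C_2=2C_1+1$. If $r<2C_2\kappa$, then $k$ is a number field and $R\ll1$. In this case (6) follows from Lemma 2.4.

Suppose instead that $r\ge2C_2\kappa$. Then $r>0$ and $R\le 2r$. Put $s=r/(3C_2)$. It suffices to bound the probability that $\operatorname{rad}(A)<s$.

Condition on $a_1,\dots,a_D$. We may assume that they form a basis and have radius less than $s$. Choose $p',q'$, depending only on these $D$ elements, with $\operatorname{dist}(a_ip',q')<s$ for $i\le D$. If $\operatorname{rad}(A)<s$, Lemma 2.2(a) shows that base points witnessing this lie within $C_1(s+\kappa)$ of $p'$ and $q'$ respectively. Hence
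$$\operatorname{dist}(a_{D+1}p',q')\le C_2(s+\kappa)\le 5r/6.$$
The set $\{a\in\operatorname{supp}\mu:\operatorname{dist}(ap',q')\le5r/6\}$ is empty or has radius less than $r$. By the minimality of $r$, its mass is less than $\sqrt\eta$. This proves (6).

**Step 3. For a suitable even $n=n(d)$, the product $g=a_1b_1^{-1}\cdots a_nb_n^{-1}$ of independent samples from $\mu$ is long with probability $1-O(\eta^c)$.**

By Lemma 2.3, we can choose an even $n=n(d)$ such that any $n$ tuples of size $m$, each of radius at least $c_0R$, admit a long product.

Fix $b_1,\dots,b_n$. Let $\mathcal E$ be the set of $(a_1,\dots,a_n)$ for which $g$ is not long, and put $\pi=\mu^{\otimes n}(\mathcal E)$. Let $A_1,\dots,A_n$ be independent tuples as in Step 2. Then
$$\mathbb P(A_1\times\dots\times A_n\subset\mathcal E)\ge\pi^{m^n}.$$
This is the usual box inequality: replace each variable in turn by $m$ independent copies, condition on the other variables, and apply Jensen's inequality to $t\mapsto t^m$.

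If $A_1\times\dots\times A_n\subset\mathcal E$, the choice of $n$ forces $\operatorname{rad}(A_i)=\operatorname{rad}(A_ib_i^{-1})<c_0R$ for some $i$. By (6), $\pi^{m^n}\ll\sqrt\eta$. This proves Step 3.

Finally, $(\lambda(\mu)\lambda(\mu)^*)^n=\mathbb E\lambda(g)$. Use Step 1 when $g$ is long and the trivial bound $1$ otherwise. $\square$

**Proposition 3.2.** *Every $\eta$-spread measure satisfies $\rho(\mu)\ll\eta^c$.*

*Proof.* Write $\rho=\rho(\mu)$. Choose $S\subset\operatorname{supp}\mu$ maximizing $\rho(\mu|_S)-\frac\rho2\mu(S)$. The maximum is at least $\rho/2$. Put $T=\lambda(\mu|_S)$ and $t=\|T\|$. Then $\mu(S)\ge t\ge\rho/2$, so $\mu_S$ is $(2\eta/\rho)$-spread. Since $T=\mu(S)\lambda(\mu_S)$, Proposition 3.1 gives a nonempty $B\subset S$ with
$$\|(TT^*)^{n/2}\lambda(\mu_B)\|^2\ll(\eta/\rho)^c.\tag{7}$$

Choose unit vectors $w_j$ with $\|TT^*w_j-t^2w_j\|\to0$, and put $u_j=T^*w_j/t$. Then $\|u_j\|\le1$ and $\langle Tu_j,w_j\rangle\to t$. The choice of $S$ gives $\rho(\mu|_{S\setminus B})\le t-\frac\rho2\mu(B)$. Subtracting the contribution of $S\setminus B$ and dividing by $\mu(B)$, we get
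$$\liminf_j\langle\lambda(\mu_B)u_j,w_j\rangle\ge\rho/2.$$
Since $(TT^*)^{n/2}w_j-t^nw_j\to0$, it follows that
$$\|(TT^*)^{n/2}\lambda(\mu_B)\|\ge t^n\rho/2\ge(\rho/2)^{n+1}.$$
Comparison with (7) gives $\rho^{2n+2+c}\ll\eta^c$. $\square$

## 4. Proof of Theorem A

We may assume that $K$ is algebraically closed. By truncation, it suffices to treat finitely supported measures.

### Specialization

**Proposition 4.1.** *Let $d\ge2$, and let $\mu$ be a finitely supported probability measure on $\mathrm{SL}_d(K)$. Suppose that $\mu$ gives mass at most $\eta$ to every proper linear subspace of $M_d(K)$ and to every coset of a finite subgroup. Then $\rho(\mu)\ll\eta^c$.*

*Proof.* For each $B\subset\operatorname{supp}\mu$ with $\mu(B)>\eta$, choose $D$ elements of $B$ whose determinant $\Delta_B$, as vectors in $M_d(K)$, is nonzero.

In positive characteristic we make one more choice. The group $\langle B^{-1}B\rangle$ is infinite. Finitely generated torsion linear groups are finite [We], so it contains an element of infinite order. That element has an eigenvalue $\theta_B$ transcendental over the prime field $\mathbb F$. Otherwise some power of it would be unipotent, and hence of finite order.

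Let $\mathcal R\subset K$ be the ring generated by the entries of the matrices in the support, the elements $\Delta_B^{-1}$ and, in positive characteristic, the $\theta_B$. We construct a homomorphism $\phi$ from $\mathcal R$ to a global field $k$.

In characteristic zero, the Nullstellensatz gives a homomorphism $\mathcal R\to\overline{\mathbb Q}$. Its image lies in a number field.

In positive characteristic, Noether normalization makes $\mathcal R$ integral over a polynomial ring $\mathbb F[x_1,\dots,x_e]$. Let $f_B(Y;x)\in\mathbb F[x][Y]$ be the minimal polynomial of $\theta_B$ over $\mathbb F(x)$. Let $N\geq 2$ exceed the total degrees of all the $f_B$. By integrality, the substitution $x_j\mapsto t^{N^j}$ extends to $\phi:\mathcal R\to\overline{\mathbb F(t)}$. Its image lies in a global function field.

Suppose that $y=\phi(\theta_B)$ were algebraic over $\mathbb F$. The substitution sends distinct monomials of $f_B(y;x)$ to distinct powers of $t$, so $f_B(y;x)=0$ identically. Then $f_B$ would divide the minimal polynomial of $y$ over $\mathbb F$, contradicting the transcendence of $\theta_B$. Thus $h(\phi(\theta_B))>0$, and (5) gives $\operatorname{rad}(\phi(B))>0$.

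In either characteristic, $\phi(B)$ spans $M_d(k)$ because $\phi(\Delta_B)\ne0$. Hence $\phi_*\mu$ is $\eta$-spread. Apply (1) and Proposition 3.2. $\square$

### Induction on the dimension

For a family $\mathcal H$ of subgroups of $\Gamma$, put $\delta_{\mathcal H}(\mu)=\sup\{\mu(gH):g\in\Gamma,\ H\in\mathcal H\}$. Say that $\Gamma$ has a *power bound relative to $\mathcal H$*, with constants $C\ge1$ and $0<c\le1$, if
$$\rho(\mu)\le C\delta_{\mathcal H}(\mu)^c$$
for all finitely supported probability measures. By scaling, the inequality then also holds for measures of mass at most $1$. When $\mathcal H$ is the family of amenable subgroups, we simply say *power bound*.

**Lemma 4.2.** *In each statement, the resulting constants depend only on the given ones.*

*(a) If $\phi:\Gamma\to\Gamma'$ has amenable kernel and $\Gamma'$ has a power bound, then so does $\Gamma$.*

*(b) If $\Gamma$ has a power bound relative to $\mathcal H$, and the members of $\mathcal H$ have power bounds with common constants, then $\Gamma$ has a power bound.*

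*(c) Power bounds pass to products of two groups and to quotients by finite normal subgroups.*

*Proof.* (a) For any homomorphism $\phi$, inequality (1) gives a power bound for $\Gamma$ relative to the preimages of amenable subgroups of $\Gamma'$. If the kernel is amenable, these preimages are amenable.

(b) We may use the same $C,c$ in all the hypotheses. Put $\delta=\delta(\mu)$. As long as a coset of a member of $\mathcal H$ carries remaining mass at least $\sqrt\delta$, remove that part of the measure.

This writes $\mu=\mu_0+\sum_{i\ge1}\mu_i$, where $\delta_{\mathcal H}(\mu_0)\le\sqrt\delta$ and each $\mu_i$ with $i\geq1$ is supported on one such coset and has mass $w_i\ge\sqrt\delta$. Then
$$\rho(\mu_0)\le C\delta^{c/2},\qquad\rho(\mu_i)\le w_iC(\delta/w_i)^c\le w_iC\delta^{c/2}.$$
Summing gives $\rho(\mu)\le2C\delta^{c/2}$.

(c) By the proof of (a), $\Gamma_1\times\Gamma_2$ has a power bound relative to the groups $A\times\Gamma_2$ with $A$ amenable. These have power bounds by (a), so (b) applies.

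Now let $N\trianglelefteq\Gamma$ be finite. Lift a measure $\mu$ on $\Gamma/N$ to a measure $\tilde\mu$ on $\Gamma$. Since $\ell^2(\Gamma/N)$ is a subrepresentation of $\ell^2\Gamma$, we have $\rho(\mu)\le\rho(\tilde\mu)$. Also $\delta(\tilde\mu)\le\delta(\mu)$. $\square$

We prove Theorem A by induction on $d$. The case $d=1$ is trivial. For $d\ge2$, let $\mathcal H$ consist of the finite subgroups and the reducible subgroups of $\mathrm{SL}_d(K)$.

A reducible group maps with abelian kernel to some $\mathrm{GL}_e(K)\times\mathrm{GL}_{d-e}(K)$ with $0<e<d$. By induction and Lemma 4.2, all members of $\mathcal H$ have power bounds with constants depending only on $d$.

We next show that $\mathrm{SL}_d(K)$ has a power bound relative to $\mathcal H$. Put $\beta=\delta_{\mathcal H}(\mu)$ and $\sigma=\check\mu*\mu$. The measure $\sigma$ is symmetric, and $\delta_{\mathcal H}(\sigma^{*j})\le\beta$ for $j\ge1$. For $0\le j<D$, define
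$$b_j=\sup\{\sigma^{*j}(W):W\le M_d(K)\text{ a linear subspace},\ \dim W\le j\}.$$
Thus $b_0=0$.

Let $1\le j<D$, and suppose that $\dim W\le j$ and $\sigma^{*j}(W)>0$. The group $\{g\in\mathrm{SL}_d(K):gW=W\}$ is reducible. Otherwise it would span $M_d(K)$ by Burnside's theorem, and $W$ would be a proper left ideal containing an invertible matrix. So for independent $a,a'$ with law $\sigma$, the probability that $a^{-1}W=a'^{-1}W$ is at most $\beta$. By Cauchy–Schwarz,
$$\sigma^{*j}(W)^2\le\mathbb E_{a,a'}\,\sigma^{*(j-1)}(a^{-1}W\cap a'^{-1}W)\le\beta+b_{j-1}.$$
Induction on $j$ gives $b_j\le2\beta^{2^{-j}}$.

Proposition 4.1 therefore applies to $\sigma^{*(D-1)}$ with $\eta=2\beta^{2^{1-D}}$. It gives
$$\rho(\mu)^{2(D-1)}=\rho(\sigma^{*(D-1)})\ll\beta^c.$$
This is the required relative bound. By Lemma 4.2(b), $\mathrm{SL}_d(K)$ has a power bound. By Lemma 4.2(c), so does $\mathrm{GL}_d(K)$, which is a quotient of $K^\times\times\mathrm{SL}_d(K)$ by a finite group. All constants depend only on $d$. This proves Theorem A. $\square$

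## 5. Three lemmas for hyperbolic groups

From now on $\Gamma$ is hyperbolic and $d$ denotes the metric of a Cayley graph. Put $|x|=d(1,x)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$.

We divide the word metric by a large integer, so that geodesic triangles are $\Delta$-thin with $\Delta=1/10$. For each $x\in\Gamma$ fix a geodesic from $1$ to $x$. For integers $0\le j\le|x|$, let $x[j]\in\Gamma$ be its point at distance $j$ from $1$. Thinness gives
$$d(x[j],y[j])\le\Delta\quad\text{whenever }j\le(x|y).\tag{8}$$

We also use the following standard facts [BH, III.H.1 and III.Γ.3]. Centralizers of elements of infinite order are virtually cyclic. There are finitely many conjugacy classes of elements of finite order. Any four points satisfy
$$d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+O(1).\tag{9}$$

Put $\bar x=x[\lfloor|x|\rfloor]$. Then $d(x,\bar x)<1$, so the map $x\mapsto\bar x$ has fibres of bounded size.

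**Lemma 5.1 (a random tree).** *There is a random tree $\mathcal T$, with vertex set $\{x\in\Gamma:|x|\in\mathbb Z\}$ and edges of length $1$, with the following properties.*

*(a) Its degrees are always $O(1)$, and $d(u,u')\le d_{\mathcal T}(u,u')+1$ for all vertices $u,u'$.*

*(b) For every $\varepsilon>0$ there is $L$ such that, for all $x,y\in\Gamma$,*
$$\mathbb P\big(d_{\mathcal T}(\bar x,\bar y)>d(x,y)+L\big)\le\varepsilon.$$

*Proof.* Give the finite spheres $\Sigma_j=\{x\in\Gamma:|x|=j\}$, $j=0,1,\dots$, independent uniformly random orders. Define the parent of $u\in\Sigma_{j+1}$ to be the first element of $\Sigma_j$ within distance $\Delta$ of $u[j]$. This defines a tree rooted at $1$ with bounded degrees.

Let $x\langle j\rangle$ be the ancestor of $\bar x$ in $\Sigma_j$. We claim that
$$d(x\langle j\rangle,x[j])\le2\Delta.\tag{10}$$
This is trivial for $j=\lfloor|x|\rfloor$. If it holds at level $j+1$, then $u=x\langle j+1\rangle$ satisfies $(u|x)\ge j+1-\Delta$. By (8), $d(u[j],x[j])\le\Delta$, and (10) follows at level $j$. Applying (10) to the last common ancestor of two vertices gives $d(u,u')\le d_{\mathcal T}(u,u')+4\Delta$. This proves (a).

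For (b), let $0\le j\le(x|y)-1$, and condition on the orders of the spheres of radius greater than $j$. These determine $u=x\langle j+1\rangle$ and $u'=y\langle j+1\rangle$. By (8) and (10), $d(u,u')\le5\Delta$. Hence $(u|u')\ge j$ and $d(u[j],u'[j])\le\Delta$.

With conditional probability at least some $c=c(\Gamma)>0$, the point $u[j]$ comes first among the elements of $\Sigma_j$ within $2\Delta$ of it. It is then the parent of both $u$ and $u'$. So for each integer $t\ge1$, except with probability at most $(1-c)^t$, the vertices $\bar x,\bar y$ have a common ancestor at level at least $\lfloor(x|y)\rfloor-t$. In that case $d_{\mathcal T}(\bar x,\bar y)\le d(x,y)+2t+2$. $\square$

Call a sequence $\alpha(0),\dots,\alpha(k)$ in $\Gamma$ an *$R$-rough geodesic of length $k$* if $\big|d(\alpha(s),\alpha(t))-|s-t|\big|\le R$ for all $s,t$.

**Lemma 5.2 (periodicity).** *Let $\alpha,\beta$ be $R$-rough geodesics of lengths $k$ and $6k$. Consider the elements $g$ for which there is an integer $\tau(g)\in[0,5k]$ with*
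$$d\big(g\alpha(s),\beta(s+\tau(g))\big)\le R\qquad(0\le s\le k).$$
*They are covered by $O_R(1)$ amenable cosets, uniformly in $k$.*

*Proof.* Cover $[0,5k]$ by $50$ intervals of length $k/10$. It suffices to treat the elements with $\tau(g)$ in one interval. Fix such an element $g_0$, and let $H$ be the set of the corresponding elements $h=g_0^{-1}g$. Put $t_h=\tau(g)-\tau(g_0)$. Then $|t_h|\le k/10$, and
$$d\big(h^{\pm1}\alpha(s),\alpha(s\pm t_h)\big)\le2R\tag{11}$$
whenever both parameters lie in $[0,k]$. Put $o=\alpha(\lfloor k/2\rfloor)$.

Suppose that some $h_0\in H$ has infinite order. For $h\in H$, four applications of (11) show that $h_0^{-1}hh_0h^{-1}$ moves $o$ by at most $8R$. Thus $hh_0h^{-1}$ takes $O_R(1)$ values. So $H$ is covered by $O_R(1)$ cosets of the centralizer of $h_0$, which is virtually cyclic.

Suppose instead that every $h\in H$ has finite order. There are finitely many conjugacy classes of such elements, so each $h$ moves some point $w$ by $O(1)$. Applying (9) to $o,h^2o,ho,w$ gives $d(o,h^2o)\le d(o,ho)+O(1)$. By (11),
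$$d(o,h^2o)\ge2|t_h|-5R,\qquad d(o,ho)\le|t_h|+3R.$$
Hence $|t_h|=O_R(1)$ and $d(o,ho)=O_R(1)$. Thus $|H|=O_R(1)$. $\square$

Paths in a forest are always understood to be simple.

**Lemma 5.3.** *Let $F$ be a finite forest with $e(F)$ edges, and let $k\ge1$ be an integer. There is a family of at most $e(F)/k$ paths of length $k$ such that every path of length at least $6k$ in $F$ contains one of them.*

*Proof.* Root each component. Select the vertices whose depth is a positive multiple of $k$ and which have a descendant $k$ levels below. Choose one downward path of length $k$ from each selected vertex. These paths are edge-disjoint, so at most $e(F)/k$ vertices are selected.

Take as our family the *upward* paths of length $k$ from the selected vertices. A path of length at least $6k$ has a monotone subpath of length $3k$. The middle third of that subpath contains a selected vertex, whose upward path lies in the subpath. $\square$

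## 6. Proofs of Theorems C and B

### Proof of Theorem C

For a finite set $P\subset\Gamma$, let $\mathcal T_P$ be the subtree of $\mathcal T$ spanned by $\bar P=\{\bar x:x\in P\}$. Its *nodes* are the points of $\bar P$ and its vertices of degree at least $3$. There are at most $2|P|$ nodes. They divide $\mathcal T_P$ into at most $2|P|$ paths, which we call *arcs*. The median of any three points of $\bar P$ is a node.

The plan is to associate $O(|P||Q|)$ amenable cosets to any two finite sets $P,Q$. We then show that for sparse random samples $P\subset X$ and $Q\subset Y$, each $g$ with $|gX\cap Y|\ge m$ is covered with probability bounded below.

**Step 1. The family of cosets.** For $k=1,2,4,\dots$, let $F_k$ be the union of the arcs of $\mathcal T_P$ of length at most $400k$. Let $F_k'$ consist of the first $400k$ and last $400k$ edges of each arc of $\mathcal T_Q$, taking the whole arc if it is shorter. An arc of length $l$ contributes $\sum_{k\ge l/400}l/k\le800$ to $\sum_ke(F_k)/k$. Therefore
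$$\sum_k\frac{e(F_k)}k\ll|P|,\qquad\sup_k\frac{e(F_k')}k\ll|Q|.$$

Apply Lemma 5.3 to $F_k$ with length $k$, and to $F'_k$ with length $6k$. Including both orientations of each path, we obtain families $\mathcal A_k$ and $\mathcal B_k$ with
$$\sum_k|\mathcal A_k||\mathcal B_k|\ll|P||Q|.$$

Let $R$ be a constant depending only on $\Gamma$, large enough for Step 2. Let $\mathcal C=\mathcal C(\mathcal T,P,Q)$ consist of:

- the singletons $\{g\}$ such that $d(gu,u')\le R$ for some node $u$ of $\mathcal T_P$ and some node $u'$ of $\mathcal T_Q$;
- the cosets given by Lemma 5.2 for each $k$ and each pair $(\alpha,\beta)\in\mathcal A_k\times\mathcal B_k$ of $R$-rough geodesics.

This is a family of $O(|P||Q|)$ amenable cosets.

**Step 2. A criterion for being covered.** There is a constant $N_0\ge 7$ such that, for every realization of $\mathcal T$ and every $W_0\subset\Gamma$ of size $N_0$, some leaf-to-leaf path of $\mathcal T_{W_0}$ contains at least seven nodes. Indeed, the tree formed by the nodes and arcs has bounded degrees and $\gg|W_0|$ vertices.

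Each node on this path is the projection to the path of a point of $\bar W_0$. We can therefore choose $z_1,\dots,z_7\in W_0$, depending only on $\mathcal T$ and $W_0$, with the following property. If $\gamma$ is the tree path from $\bar z_1$ to $\bar z_7$, then $\bar z_i$ projects to $\gamma(s_i)$, where $0=s_1<s_2<\dots<s_7$.

Take $L$ from Lemma 5.1(b) with $\varepsilon=1/(2N_0^2)$. Say that $\mathcal T$ is *good for $(g,W_0)$* if $d_{\mathcal T}(\bar x,\bar y)\le d(x,y)+L$ for all pairs in $W_0$ and all pairs in $g^{-1}W_0$. For fixed $g$ and $W_0$, this has probability at least $1/2$.

*Claim. If $\mathcal T$ is good for $(g,W_0)$ and*
$$z_1,z_3,z_5,z_7\in gP,\qquad z_2,z_4,z_6\in Q,\tag{12}$$
*then $g$ lies in a member of $\mathcal C$.*

None of the implied constants in the proof of the claim depends on $R$. Put $x_i=g^{-1}z_i$. Goodness and Lemma 5.1(a) show that $d_{\mathcal T}(\bar z_i,\bar z_j)$ and $d_{\mathcal T}(\bar x_i,\bar x_j)$ both equal $d(z_i,z_j)+O(1)$.

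Let $\gamma'$ be the tree path from $\bar x_1$ to $\bar x_7$, and let $\gamma'(s_i')$ be the projection of $\bar x_i$ to it. The numbers $s_i$ and $s_i'$ are Gromov products in the tree, so $|s_i-s_i'|\le C_3$ for some constant $C_3\ge1$.

By Lemma 5.1(a), both $w=\gamma(s)$ and $w=g\gamma'(s)$ satisfy
$$d(z_1,w)\le s+O(1),\qquad d(w,z_7)\le d(z_1,z_7)-s+O(1).$$
Lemma 5.1(a) and the triangle inequality now show that $\gamma$ and $\gamma'$ are $O(1)$-rough geodesics. Moreover, (9) gives
$$d(g\gamma'(s),\gamma(s))=O(1)\tag{13}$$
whenever both points are defined.

By (12), $\gamma'(s_3')$ and $\gamma'(s_5')$ are nodes of $\mathcal T_P$. Also $\gamma[s_2,s_6]\subset\mathcal T_Q$, and $\gamma(s_4)$ is a node of $\mathcal T_Q$. Put $l=s_5-s_3$.

If $l<100C_3$, then (13) gives $d(g\gamma'(s_3'),\gamma(s_4))=O(1)$. For large enough $R$, the singleton $\{g\}$ belongs to $\mathcal C$.

Otherwise choose a power of two $k$ with $100k\le l<200k$. Then $C_3<2k$. The path $\gamma'[s_3',s_5']$ joins two nodes and has length at most $400k$, so it lies in $F_k$. The path $\gamma[s_3,s_5]$ passes through a node and has length at most $400k$, so it lies in $F'_k$.

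The interval $[s_3,s_5]\cap[s_3',s_5']$ has length at least $36k$. It therefore has a subinterval of length $6k$ on which $\gamma$ is a path $\beta\in\mathcal B_k$. That subinterval in turn has a subinterval of length $k$ on which $\gamma'$ is a path $\alpha\in\mathcal A_k$. For large enough $R$, both paths are $R$-rough geodesics, and by (13) $g$ satisfies the condition of Lemma 5.2 for $(\alpha,\beta)$. This proves the claim.

**Step 3. Sampling.** At most $|X||Y|$ elements $g$ have $gX\cap Y\ne\emptyset$, and each has mass at most $\delta(\mu)$. This proves the theorem for $m<N_0$. Assume now that $m\ge N_0$.

Form $P\subset X$ and $Q\subset Y$ by keeping each element with probability $1/m$. All these choices are independent of each other and of $\mathcal T$. Then
$$\mathbb E|\mathcal C|\ll|X||Y|/m^2.$$

Fix $g$ with $|gX\cap Y|\ge m$, and put $W=(gX\cap Y)\cap(gP\cup Q)$. Comparison with a binomial variable with parameters $m$ and $1/m$ gives
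$$\mathbb P(|W|\ge N_0)\ge\binom m{N_0}m^{-N_0}(1-1/m)^{m-N_0}\ge e^{-1}N_0^{-N_0}.$$

Condition on such a $W$, and choose $W_0\subset W$ of size $N_0$ by a fixed rule. With probability at least $1/2$, the tree is good for $(g,W_0)$. Condition also on such a tree. This determines $z_1,\dots,z_7$.

Under this conditioning, the pairs of indicators $(1_{z\in gP},1_{z\in Q})$ are independent for different $z\in W$. Each indicator equals $1$ with probability at least $1/2$. So (12) holds with conditional probability at least $2^{-7}$.

By the claim, $g$ is covered by $\mathcal C$ with probability $\gg1$. The family $\mathcal C$ does not depend on $g$, so
$$\mu\{g:|gX\cap Y|\ge m\}\ll\mathbb E\,\mu\Big(\bigcup\mathcal C\Big)\le\delta(\mu)\,\mathbb E|\mathcal C|\ll\delta(\mu)\frac{|X||Y|}{m^2}.\qquad\square$$

### Proof of Theorem B

Put $\delta=\delta(\mu)$. We have $\sum_{m\ge1}\min(1,a^2/m^2)\le2a$ for $a\ge0$. So Theorem C gives, for finite $X$ and $Y$,
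$$\langle\lambda(\mu)1_X,1_Y\rangle=\sum_{m\ge1}\mu\{g:|gX\cap Y|\ge m\}\ll\sqrt{\delta|X||Y|}.\tag{14}$$
The left side is also at most $\min(|X|,|Y|)$.

To bound $\rho(\mu)$ it suffices to consider nonnegative unit vectors $f,f'$. For $i,j\in\mathbb Z$, put
$$X_i=\{2^i\le f<2^{i+1}\},\qquad Y_j=\{2^j\le f'<2^{j+1}\}.$$
Then $\sum_i4^i|X_i|\le1$ and $\sum_j4^j|Y_j|\le1$, and
$$\langle\lambda(\mu)f,f'\rangle\le4\sum_{i,j}2^{i+j}\langle\lambda(\mu)1_{X_i},1_{Y_j}\rangle.$$

Let $M=\lceil\log_2(1/\delta)\rceil$. By (14) and Cauchy–Schwarz, the terms with $|i-j|\le M$ contribute $O((2M+1)\sqrt\delta)$ to the sum. The terms with $j<i-M$ contribute at most $\sum_i2^{2i-M}|X_i|\le2^{-M}\le\delta$. The same bound holds for the terms with $i<j-M$. Hence $\rho(\mu)\ll\sqrt\delta\log(e/\delta)$. In particular, there is a modulus of order $\varepsilon^2/\log^2(1/\varepsilon)$ as $\varepsilon\to0$.

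It remains to prove optimality. Every non-elementary hyperbolic group contains the free group $F_2$, so it suffices to work in $F_2$ with its usual word metric. Let $\mu_n$ be uniform on the sphere of radius $n$, which has $4\cdot3^{n-1}$ elements. The classical formula for its norm [Co, FP] is
$$\rho(\mu_n)=(1+n/2)\,3^{-n/2}.$$

Amenable subgroups of $F_2$ are cyclic. A coset $g\langle u\rangle$ with $u\ne1$ meets a sphere in at most three points. Indeed, $|gu^j|$ is the distance from $g^{-1}$ to $u^j$. The points $u^j$ are all equally far from the axis of $u$ and have distinct projections to it. At most one has the same projection as $g^{-1}$. Among the others, a given distance from $g^{-1}$ occurs at most once on each side of that projection.

Thus $\delta(\mu_n)\asymp3^{-n}$. For small $\varepsilon$, take the largest $n$ with $\rho(\mu_n)>\varepsilon$. Then $\delta(\mu_n)\asymp\varepsilon^2/\log^2(1/\varepsilon)$, so no modulus has larger order. $\square$
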